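# A semicircular model for the von Neumann algebra of a graph of groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the II$_1$ factors of the non-amenable Baumslag–Solitar groups. For $2\le|m|<|n|$ the factor $L(BS(m,n))$ depends only on $|m/n|$, which Meesschaert and Vaes showed to be an invariant, and its fundamental group is $\mathbb R_{>0}$. More generally, we identify the von Neumann algebra of a non-amenable, non-unimodular finite graph of abelian groups with finite-index edge groups as a semicircular algebra built from a type III equivalence relation. For factors, this relation is a complete invariant. For generalised Baumslag–Solitar groups it carries the same information as the closure of the modular group.

## 1. Introduction

In this article we build a model for the group von Neumann algebra of a graph of abelian groups, and use it to decide when two such algebras are isomorphic. The main application is to the groups $BS(m,n)=\langle a,t\mid ta^mt^{-1}=a^n\rangle$. For $2\le |m|<|n|$ and $2\le|m'|<|n'|$ we prove that
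$$L(BS(m,n))\cong L(BS(m',n'))\quad\Longleftrightarrow\quad |m/n|=|m'/n'|.\tag{1.1}$$

Graphs of groups encode group actions on trees [Ser80, Bas93], and one would like to know how much of this data an operator algebra retains. A $C^*$-algebra for the action on the boundary of the tree was introduced in [BMPST17]. Mundey and Rennie [MR20] assembled a Cuntz–Pimsner model for it from the edge groups, and computed its $K$-theory for generalised Baumslag–Solitar groups. This work was continued in [BSTW23, Wu24]. We take up the same question, for the same examples, at the level of the group von Neumann algebra. Our model is also assembled edge by edge and acts on a Fock space.

The factors in (1.1) are prime and have no Cartan subalgebra, by work of Fima [Fim11]. The closest result to ours is due to Meesschaert and Vaes [MV14]. They attached an equivalence relation of type III$_{|m/n|}$ to $L(BS(m,n))$ and so proved the implication $\Rightarrow$ in (1.1). Their theorem does not decide whether, for instance, $BS(2,3)$, $BS(2,-3)$ and $BS(4,6)$ have the same factor. We know of no earlier isomorphism between the factors of two non-isomorphic groups in this family.

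In Section 3 we associate a nonsingular equivalence relation $\mathcal R_{\mathcal G}$ to a graph of abelian groups $\mathcal G$. To any such relation $\mathcal R$ we associate an algebra $\Phi(\mathcal R)$, which is an instance of Shlyakhtenko's operator-valued semicircular systems [Shl99]. Our main result, Theorem 4.1, states that
$$L(\pi_1(\mathcal G))\cong\Phi(\mathcal R_{\mathcal G})$$
whenever $\mathcal G$ is reduced and non-unimodular and $\pi_1(\mathcal G)$ is non-amenable.

The proof rests on a mismatch of scalings. A projection of trace $t$ has weight $t$ as a subset of a measure space, but a free circular element supported on it has free dimension proportional to $t^2$. A finite measure of free dimension would therefore yield an invariant measure for $\mathcal R_{\mathcal G}$, and there is none. We deduce that one small circular element generates as much as infinitely many large ones. The quadratic scaling is that of Dykema and Rădulescu [Dyk94, Răd94]. Related absorption phenomena occur for free Araki–Woods factors [Shl97], and in the measure equivalence classification of Baumslag–Solitar groups announced by Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wróbel. We use neither of these.

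In Section 5 we show that $\mathcal R_{\mathcal G}$ can be recovered from the factor, following the strategy of [MV14]. It is therefore a complete invariant. In Section 6 we compute it for all non-amenable, non-unimodular generalised Baumslag–Solitar groups. Each of these has the same factor as some $BS(m,n)$ or as one further group, and all of these factors have fundamental group $\mathbb R_{>0}$.

We do not treat unimodular groups. There the problem contains the isomorphism problem for free group factors (Remark 6.6).

## 2. Preliminaries

### 2.1. Graphs of groups

We use the conventions of [MR20]. A graph $\Gamma=(\Gamma^0,\Gamma^1,r,s)$ has an edge reversal $e\mapsto\bar e$ and an orientation $\Gamma^1_+$. A graph of groups $\mathcal G=(\Gamma,G)$ consists of a connected graph, groups $G_v$ and $G_e=G_{\bar e}$, and monomorphisms $\alpha_e\colon G_e\to G_{r(e)}$. We put $n_e=[G_{r(e)}:\alpha_e(G_e)]$.

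*Throughout, $\Gamma$ is finite, every $G_v$ is countable and abelian, and every $n_e$ is finite.*

The fundamental groupoid $\Pi(\mathcal G)$ has object set $\Gamma^0$. It is generated by the groups $G_v$ and by arrows $t_e$ from $s(e)$ to $r(e)$, subject to
$$t_{\bar e}=t_e^{-1},\qquad t_e\alpha_{\bar e}(g)t_e^{-1}=\alpha_e(g)\quad(g\in G_e).$$
Its isotropy group at any vertex is $\pi_1(\mathcal G)$. By the normal form theorem [Ser80, I.5.2], a word $g_0t_{e_1}g_1\cdots t_{e_k}g_k$ with $k\ge1$ lies in no $G_v$ unless it has a subword $t_e\alpha_{\bar e}(g)t_{\bar e}$.

**Definition 2.1.** The *modular group* $\Lambda(\mathcal G)\le\mathbb Q_{>0}$ consists of the products $\prod_i n_{e_i}/n_{\bar e_i}$ over closed paths $e_1\cdots e_k$. We call $\mathcal G$ *unimodular* if $\Lambda(\mathcal G)=\{1\}$, and *reduced* if $n_e\ge2$ whenever $e$ is not a loop. We call $\mathcal G$ *admissible* if it is reduced, is not unimodular, and has non-amenable fundamental group.

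An edge that is not a loop and has $n_e=1$ can be contracted, by identifying $G_{r(e)}$ with a subgroup of $G_{s(e)}$. This changes neither $\pi_1(\mathcal G)$ nor $\Lambda(\mathcal G)$. Assuming that $\mathcal G$ is reduced therefore excludes no groups.

### 2.2. Tracial algebras and free products

A *tracial algebra* is a von Neumann algebra with separable predual and a fixed faithful normal finite trace $\tau$, not necessarily normalised. Inclusions are unital and trace-preserving, and $E_B$ is the trace-preserving expectation onto $B$. We write $N_1\cong_BN_2$ for a trace-preserving isomorphism that is the identity on $B$. Bimodules are separable Hilbert bimodules. The Connes tensor product $\otimes_B$ does not depend on the trace. The hyperfinite II$_1$ factor is denoted by $R$.

We need the following known facts.

- **(F1)** For $1<r,s\le\infty$ and $t>0$, we have $L(\mathbb F_r)*L(\mathbb F_s)\cong L(\mathbb F_{r+s})$ and $L(\mathbb F_r)^t\cong L(\mathbb F_{1+(r-1)/t^2})$ [Dyk94, Răd94].
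- **(F2)** With uniform traces, $\mathbb C^n*\mathbb C^m\cong L(\mathbb F_{2-1/n-1/m})$ if $n,m\ge2$ and $nm>4$ [Dyk93].
- **(F3)** If $N$ is hyperfinite or an interpolated free group factor, then $N*L(\mathbb F_\infty)\cong L(\mathbb F_\infty)$ [Dyk93, Dyk94].
- **(F4)** Let $N=N_1*_AN_2$ with $A$ abelian, let $p\in A$ be a projection, and let $Q\subseteq pN_1p$ be of type II$_1$. Then $Q'\cap pNp\subseteq pN_1p$. This is a case of [IPP08, Theorem 1.1].
- **(F5)** A hyperfinite algebra of type II$_1$ with separable predual and centre $Z$ is isomorphic to $Z\bar\otimes R$ [Tak03, Chapter XVI].

### 2.3. Equivalence relations

Let $(X,\mu)$ be a standard finite measure space and put $A=L^\infty(X,\mu)$. Equivalence relations are Borel and nonsingular, with countable classes [FM77]. We ignore null sets.

A *complete section* is a set meeting almost every class. A relation $\mathcal R$ is of *type III* if it has no nonzero $\sigma$-finite invariant measure absolutely continuous with respect to $\mu$. Such a relation is isomorphic to its restriction to any complete section.

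A *partial isomorphism* is a nonsingular Borel isomorphism $\theta\colon U\to V$ between subsets of $X$. We write $[[\mathcal R]]$ for those whose graph lies in $\mathcal R$, and put
$$\omega_\theta=\frac{d(\mu\circ\theta)}{d\mu},\qquad \theta_*(a)=(a1_U)\circ\theta^{-1}\quad(a\in A).$$
Let $L^2(\theta)$ be $L^2(U)$ with the $A$-bimodule structure $a\cdot\xi\cdot b=(a\circ\theta)\xi b$. Then $\overline{L^2(\theta)}\cong L^2(\theta^{-1})$ and $L^2(\theta)\otimes_AL^2(\theta')\cong L^2(\theta\theta')$. The $A$-bimodule $L^2(\mathcal R)$ is $\bigoplus_iL^2(\theta_i)$, for any partition of $\mathcal R$ into graphs of maps $\theta_i\in[[\mathcal R]]$.

**Definition 2.2.** An inclusion $A\subseteq B$ is *factorial* if $A'\cap B$ is of type II$_1$ with centre $A$. For a partial isomorphism $\theta\colon U\to V$ put
$$B_\theta=\{u\in1_VB1_U\mid ua=\theta_*(a)u\text{ for all }a\in A\}.$$
We say that $\theta$ is *implemented* in $B$ if $B_\theta1_S\neq0$ for every non-null $S\subseteq U$.

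We have $B_\theta^*=B_{\theta^{-1}}$ and $B_\theta B_{\theta'}\subseteq B_{\theta\theta'}$, and $B_\theta$ is a bimodule over $A'\cap B$. If a vector of $L^2(B)$ satisfies the relations defining $B_\theta$, then its polar part lies in $B_\theta$.

**Lemma 2.3.** *Let $A\subseteq B$ be factorial, and put $P=A'\cap B$.*

1. *The implemented partial isomorphisms are closed under restriction, inversion, composition and countable disjoint unions.*
2. *If $\theta\colon U\to V$ is implemented, then every projection $q\in P1_V$ is an orthogonal sum $\sum_iu_iu_i^*$ for some partial isometries $u_i\in B_\theta$.*

*Proof.* The join of the left supports of the elements of $B_\theta$ is invariant under the unitaries of $P$, so it lies in $A$. Since $1_{\theta(S)}B_\theta=B_\theta1_S$, this join is $1_V$ exactly when $\theta$ is implemented.

In (1) only composition needs an argument. Suppose that $\theta$ and $\theta'$ are implemented, and that $S$ is a non-null subset of the domain of $\theta\theta'$. The left supports of $B_{\theta'}1_S$ have join $1_{\theta'(S)}$, so $B_\theta B_{\theta'}1_S\ne0$.

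For (2), if $q\ne0$ then $qB_\theta\neq0$. Taking a polar part gives $u\in B_\theta$ with $0\ne uu^*\le q$. Now take a maximal family of such $u$ with orthogonal ranges. ∎

### 2.4. Bimodules and semicircular systems

We refer to [Shl99] and [KV19, Section 3] for the following construction. Let $H$ be a bimodule over a tracial algebra $B$. Give $H^s=H\oplus\overline H$ the involution $J(\xi,\bar\eta)=(\eta,\bar\xi)$, and form the Fock space
$$\mathcal F=L^2(B)\oplus\bigoplus_{k\ge1}(H^s)^{\otimes_Bk}.$$
For a left and right bounded vector $\xi\in H^s$ put $W(\xi)=\ell(\xi)+\ell(J\xi)^*$, where $\ell$ denotes the creation operator.

**Definition 2.4.** The algebra $\Phi(B,H)$ is the von Neumann algebra generated by $B$ and the operators $W(\xi)$.

The vacuum defines a faithful trace on $\Phi(B,H)$ that extends $\tau$. It identifies $L^2(\Phi(B,H))$ with $\mathcal F$ and $W(\xi)$ with $\xi$. In particular, any dense set of bounded vectors suffices to generate. *The inclusion $B\subseteq\Phi(B,H)$ depends only on $(B,\tau)$ and the isomorphism class of $H$.*

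The operators $x_i=W(\xi_i)$ satisfy
$$E_B(x_1\cdots x_k)=\sum_{j=2}^kE_B\big(x_1E_B(x_2\cdots x_{j-1})x_j\big)E_B(x_{j+1}\cdots x_k).\tag{2.1}$$
This recursion determines all moments from the bimodule, and so gives a recognition principle. Suppose that a tracial algebra $N$ is generated by $B$ and a $*$-closed $B$-subbimodule $\mathcal W$ satisfying (2.1). If the closure of $\mathcal W$ in $L^2(N)$, with its involution, is isomorphic to $(H^s,J)$, then $N\cong_B\Phi(B,H)$.

**Proposition 2.5.** *Let $B$ and $C$ be tracial algebras.*

1. *$\Phi(B,\bigoplus_iH_i)$ is the free product over $B$ of the algebras $\Phi(B,H_i)$.*
2. *If $B\subseteq C$, then $C*_B\Phi(B,H)\cong_C\Phi(C,L^2(C)\otimes_BH\otimes_BL^2(C))$.*
3. *$\Phi(B,(L^2(B)\otimes L^2(B))^{\oplus k})\cong_BB*L(\mathbb F_{2k})$ for $1\le k\le\infty$.*
4. *$C\bar\otimes\Phi(B,H)\cong\Phi(C\bar\otimes B,L^2(C)\otimes H)$ over $C\bar\otimes B$.*
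5. *If $p\in B$ is a projection with central support $1$, then $p\Phi(B,H)p\cong_{pBp}\Phi(pBp,pHp)$.*
6. *Let $g\in B$ be positive and central, with $g\xi=\xi g$ for all $\xi\in H$. Then $g$ is central in $\Phi(B,H)$. If $g$ has support $1$, then replacing $\tau$ by $\tau(g\,\cdot)$ changes only the trace of $\Phi(B,H)$.*

*Proof.* Parts (1) and (2) are the standard freeness properties of the construction [Shl99, KV19]. Part (3) follows from (2) and Voiculescu's identification $\Phi(\mathbb C,\mathbb C^k)\cong L(\mathbb F_{2k})$.

Let $\mathcal W$ be the set of all $W(\xi)$. For (4), apply the recognition principle to the algebraic tensor product $C\odot\mathcal W$. For (6), apply it to $\mathcal W$ itself, noting that $E_B$ is unchanged.

For (5), the set $p\mathcal Wp$ satisfies (2.1) over $pBp$. Choose partial isometries $u_i\in B$ with $u_iu_i^*\le p$ and $\sum_iu_i^*u_i=1$. Inserting this sum between the factors of $px_1\cdots x_kp$ shows that $p\mathcal Wp$ and $pBp$ generate the corner. ∎

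## 3. The graph of groups equivalence relation

### 3.1. The relation

For $v\in\Gamma^0$ let $X_v$ be the dual group $\widehat{G_v}$ with its Haar probability measure. Let $(X,\mu)$ be the disjoint union of the $X_v$. For $e\in\Gamma^1$ the restriction map
$$\rho_e\colon X_{r(e)}\to\widehat{G_e},\qquad\chi\mapsto\chi\circ\alpha_e,$$
is a surjection with kernel of order $n_e$.

**Definition 3.1** (The graph of groups relation). Let $\mathcal R_e$ be the equivalence relation on $X$ generated by the pairs $(x,y)\in X_{r(e)}\times X_{s(e)}$ with $\rho_e(x)=\rho_{\bar e}(y)$. Let $\mathcal R_{\mathcal G}$ be the relation generated by all the $\mathcal R_e$.

A Borel section of $\rho_e$ identifies $X_{r(e)}$ with $\widehat{G_e}\times\{1,\dots,n_e\}$, with the uniform measure on the second factor. We call the sets $\widehat{G_e}\times\{i\}$ *sheets*. The maps $(z,j)\mapsto(z,i)$ from a sheet of $\rho_{\bar e}$ to a sheet of $\rho_e$ are the *branches* of $e$. They generate $\mathcal R_e$, and each has $\omega_\theta=n_{\bar e}/n_e$. Every $X_v$ is a complete section for $\mathcal R_{\mathcal G}$, because $\Gamma$ is connected.

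**Proposition 3.2.** *If $\mathcal G$ is not unimodular, then $\mathcal R_{\mathcal G}$ is of type III.*

*Proof.* Let $h\mu$ be invariant, with $h\colon X\to[0,\infty)$. Then $h\circ\theta=(n_e/n_{\bar e})h$ for every branch $\theta$ of $e$. So the distribution of $h$ on $X_{r(e)}$ is the image of its distribution on $X_{s(e)}$ under multiplication by $n_e/n_{\bar e}$.

It follows that the distribution of $h$ on each $X_v$ is a probability measure on $[0,\infty)$ invariant under $\Lambda(\mathcal G)$. As $\Lambda(\mathcal G)\ne\{1\}$, it is the point mass at $0$. ∎

### 3.2. The algebra of a relation

In this subsection $\mathcal R$ is any equivalence relation on $(X,\mu)$, and $A=L^\infty(X,\mu)$.

**Definition 3.3** (The model). Put $\Phi(\mathcal R)=\Phi(\mathcal R,\mu)=\Phi(A,L^2(\mathcal R)^{\oplus\infty})$.

If $\mathcal S\subseteq\mathcal R$ is a subrelation, then $L^2(\mathcal S)\subseteq L^2(\mathcal R)$. Proposition 2.5(1) gives
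$$\Phi(\mathcal R)\cong_A\Phi(\mathcal S)*_A\Phi(\mathcal R).\tag{3.1}$$
For the trivial relation, $\Phi(\mathcal S)=A\bar\otimes L(\mathbb F_\infty)$. With (F3) we obtain
$$\Phi(\mathcal R)\cong_A(A\bar\otimes L(\mathbb F_\infty))*_A\Phi(\mathcal R)\cong_A(A\bar\otimes R)*_A\Phi(\mathcal R).\tag{3.2}$$

**Lemma 3.4.** *The inclusion $A\subseteq\Phi(\mathcal R)$ is factorial, and its relative commutant contains $A\bar\otimes L(\mathbb F_\infty)$. A partial isomorphism is implemented if and only if it lies in $[[\mathcal R]]$. The centre of $\Phi(\mathcal R)$ consists of the $\mathcal R$-invariant functions in $A$.*

*Proof.* The first sentence follows from (3.2) and (F4).

The Fock space contains $L^2(\mathcal R)$, and taking polar parts shows that every element of $[[\mathcal R]]$ is implemented. Conversely, the Fock space is a direct sum of bimodules $L^2(\theta)$ with $\theta\in[[\mathcal R]]$. So it has no nonzero vector implementing a map whose graph is disjoint from $\mathcal R$.

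The centre of $\Phi(\mathcal R)$ lies in the centre $A$ of the relative commutant. An element of $A$ commutes with all vectors of the Fock space exactly when it is invariant. ∎

**Proposition 3.5.** *If $p\in\Phi(\mathcal R)$ is a projection with central support $1$, then $p\Phi(\mathcal R)p\cong\Phi(\mathcal R)$. The isomorphism class of $\Phi(\mathcal R,\mu)$ depends only on $\mathcal R$ and the measure class of $\mu$.*

*Proof.* Put $H=L^2(\mathcal R)^{\oplus\infty}$ and $P=A\bar\otimes R$. By (3.2) and Proposition 2.5(2),
$$\Phi(\mathcal R,\mu)\cong_A\Phi(P,L^2(P)\otimes_AH\otimes_AL^2(P)).$$
Given a measurable $f\colon X\to(0,1]$, choose a projection $q\in P$ with $E_A(q)=f$. It has central support $1$, and the trace of $qPq$ restricts to $f\mu$ on its centre $Aq\cong A$.

The left $qPq$-modules $(qL^2(P))^{\oplus\infty}$ and $L^2(qPq)^{\oplus\infty}$ are isomorphic, since both are faithful of infinite multiplicity. On each of them the right action of $A$ is the action of the centre. They are therefore isomorphic as $qPq$–$A$-bimodules. Since $H\cong H^{\oplus\infty}$, parts (5) and (2) of Proposition 2.5 give
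$$q\Phi(\mathcal R,\mu)q\cong\Phi\big(qPq,L^2(qPq)\otimes_AH\otimes_AL^2(qPq)\big)\cong qPq*_A\Phi(\mathcal R,f\mu).$$
By (F5) there is an isomorphism $qPq\cong A\bar\otimes R$, which we may take to be the identity on $A$. Now (3.2) yields
$$q\Phi(\mathcal R,\mu)q\cong\Phi(\mathcal R,f\mu).\tag{3.3}$$

Take $f$ to be the centre-valued trace of $p$, which is an invariant function by Lemma 3.4. Then $q$ is equivalent to $p$, and $\Phi(\mathcal R,f\mu)\cong\Phi(\mathcal R,\mu)$ by Proposition 2.5(6). This proves the first claim.

By the first claim and (3.3), $\Phi(\mathcal R,\mu)\cong\Phi(\mathcal R,f\mu)$ for every $f\colon X\to(0,1]$. For the second claim, compare two equivalent finite measures with their minimum. ∎

## 4. A semicircular model for $L(\pi_1(\mathcal G))$

This section is devoted to our main result.

**Theorem 4.1.** *If $\mathcal G$ is admissible, then $L(\pi_1(\mathcal G))\cong\Phi(\mathcal R_{\mathcal G})$.*

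We first write an amplification of $L(\pi_1(\mathcal G))$ as a free product of edge algebras. We then split off a circular element from one edge and show that it may be replaced by a copy of $\Phi(\mathcal R_{\mathcal G})$. Finally, this copy absorbs all the edge algebras.

### 4.1. The edge algebras

Call an edge *wide* if $n_e,n_{\bar e}\ge2$ and $n_en_{\bar e}>4$, and *balanced* if $n_e=n_{\bar e}\le2$. Call $\mathcal G$ *prepared* if it has no loops, has a wide edge, and has a spanning tree each of whose edges is wide or balanced.

The next lemma uses the standard slide and expansion moves (see [For02]).

**Lemma 4.2.** *If $\mathcal G$ is admissible, then there is a prepared $\mathcal G'$ with $\pi_1(\mathcal G')\cong\pi_1(\mathcal G)$ and $\mathcal R_{\mathcal G'}\cong\mathcal R_{\mathcal G}$.*

*Proof.* We first produce a wide edge. Some edge $e$ has $n_e>n_{\bar e}$. If it is not wide, then $n_{\bar e}=1$, and so $e$ is a loop at some vertex $v$. Conjugation by $t_e$ is then an endomorphism $\phi$ of $G_v$ whose image has index $n_e\ge2$.

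There is an edge $f\notin\{e,\bar e\}$ with $r(f)=v$. Otherwise $\pi_1(\mathcal G)$ would be an ascending HNN extension of an abelian group, and hence amenable. Replacing the generator $t_f$ by $t_e^2t_f$ replaces $\alpha_f$ by $\phi^2\circ\alpha_f$ and multiplies $n_f$ by $n_e^2$. If $f$ is a loop, do the same for $\bar f$. The graph of groups is still reduced, and $f$ is now wide.

The relation has not changed. Indeed, $\chi$ is $\mathcal R_e$-related to $\chi\circ\phi^2$, and $\chi\mapsto\chi\circ\phi^2$ maps $X_v$ onto $X_v$. Hence the old and new versions of $\mathcal R_f$ generate the same relation together with $\mathcal R_e$.

Next, for each loop at a vertex $v$, add a vertex $v'$ with $G_{v'}=G_v$. Join it to $v$ by an edge with group $G_v$ and identity maps, and move one end of the loop to $v'$. The fundamental group is unchanged. The old relation is the restriction of the new one to a complete section, so the two are isomorphic by Proposition 3.2.

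In a reduced graph of groups, every edge that is not a loop is wide or balanced. So any old spanning tree, together with the new edges, is as required. ∎

For the rest of this section $\mathcal G$ is prepared and $\mathcal R=\mathcal R_{\mathcal G}$ is of type III.

Let $M$ be the von Neumann algebra of the regular representation of $\Pi(\mathcal G)$. Give it the trace that is $1$ on identity arrows and $0$ on all other arrows. It contains
$$A=\bigoplus_vL(G_v)=L^\infty(X,\mu).$$
Writing $1_v$ for the unit of $L(G_v)$, we have $1_vM1_v=L(\pi_1(\mathcal G))$, and $M$ is a matrix algebra over this corner.

For $e\in\Gamma^1_+$ let $M_e$ be generated by $A$ and $t_e$. By the normal form theorem, $M$ is the free product over $A$ of the algebras $M_e$.

Put $z_e=1_{r(e)}+1_{s(e)}$ and $Z_e=L(G_e)$. The projection $z_e$ is central in $M_e$, and $M_e(1-z_e)=A(1-z_e)$. Moreover,
$$M_ez_e=M_2\big(L(G_{r(e)})*_{Z_e}L(G_{s(e)})\big).$$
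The sheets give $L(G_{r(e)})=Z_e\bar\otimes\mathbb C^{n_e}$, and similarly at $s(e)$. So the inclusion $Az_e\subseteq M_ez_e$ is
$$Z_e\bar\otimes D_e\subseteq Z_e\bar\otimes N_e,\qquad D_e=\mathbb C^{n_e}\oplus\mathbb C^{n_{\bar e}}\subseteq N_e=M_2(\mathbb C^{n_e}*\mathbb C^{n_{\bar e}}).\tag{4.1}$$

We record three properties of these algebras.

- **(E1)** If $e$ is wide, then $N_e$ is an interpolated free group factor, by (F1) and (F2). Otherwise $N_e$ is of type I.
- **(E2)** If $e$ is balanced, then all minimal projections of $D_e$ are equivalent in $N_e$. This is clear for $n_e=1$. For $n_e=2$, the two generating reflections of $\mathbb Z_2*\mathbb Z_2$ have infinite conjugacy classes, so their spectral projections have centre-valued trace $1/2$.
- **(E3)** If $p\in\mathbb C^{n_e}$ and $p'\in\mathbb C^{n_{\bar e}}$ are minimal projections of $D_e$, then $pN_ep'\ne0$. Indeed, two nonzero free projections have nonzero product.

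**Lemma 4.3.** *We have $M*_A\Phi(\mathcal R)\cong_A\Phi(\mathcal R)$.*

*Proof.* By (3.1), $\Phi(\mathcal R)$ is the free product over $A$ of itself and all the $\Phi(\mathcal R_e)$. It therefore suffices to show that $M_e*_A\Phi(\mathcal R_e)\cong_A\Phi(\mathcal R_e)$ for each $e$.

The projection $z_e$ is central in both algebras, and they agree under $1-z_e$. Under $z_e$ the bimodule $L^2(\mathcal R_e)$ is $L^2(Z_e)\otimes(L^2(D_e)\otimes L^2(D_e))$. By Proposition 2.5 and (4.1), the two algebras there are
$$Z_e\bar\otimes(N_e*L(\mathbb F_\infty))\qquad\text{and}\qquad Z_e\bar\otimes(D_e*L(\mathbb F_\infty)).$$
By (E1) and (F3), both free products are isomorphic to $L(\mathbb F_\infty)$. Any two embeddings of $D_e$ in a II$_1$ factor that induce the same trace are unitarily conjugate. So the isomorphism can be chosen to fix $D_e$. ∎

**Lemma 4.4.** *There are a tracial algebra $B$ with $A\subseteq B\subseteq M$ and a projection $q\in A'\cap B$ such that:*

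1. *$M\cong_B\Phi(B,L^2(B)q\otimes_AqL^2(B))$;*
2. *the set $\{E_A(q)>0\}$ is a complete section for $\mathcal R$;*
3. *$A\subseteq B$ is factorial, and every element of $[[\mathcal R]]$ is implemented in $B$.*

*Proof.* Fix a wide edge $d\in\Gamma^1_+$, and write $N_d\cong L(\mathbb F_r)$. Choose a multiple $k$ of $2n_dn_{\bar d}$ with $k^2(r-1)>2$. By (F1),
$$N_d\cong M_k(\mathbb C)\otimes(Q*L(\mathbb F_2)),\qquad Q=L(\mathbb F_{k^2(r-1)-1}).$$
After a unitary conjugation, $D_d$ lies in the diagonal of $M_k(\mathbb C)$. Put $N_0=M_k(\mathbb C)\otimes Q$ and $p=e_{11}\otimes1$. Then $N_0$ is a II$_1$ factor containing $D_d$, and $p$ lies under a minimal projection of $D_d$. Parts (3) and (4) of Proposition 2.5 give
$$N_d\cong_{N_0}\Phi(N_0,L^2(N_0)p\otimes pL^2(N_0)).$$

Let $B_d=(Z_d\bar\otimes N_0)\oplus A(1-z_d)$ and $q=1\otimes p$. Then $q$ commutes with $A$, and $Aq=Z_d\otimes p$. Hence
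$$M_d\cong_{B_d}\Phi(B_d,L^2(B_d)q\otimes_AqL^2(B_d)).$$
Put $B_e=M_e$ for $e\neq d$, and let $B$ be the free product over $A$ of all the $B_e$. Then $M=B*_{B_d}M_d$, so (1) follows from Proposition 2.5(2).

The set $\{E_A(q)>0\}$ is a sheet of $\rho_d$ or $\rho_{\bar d}$, which gives (2).

For (3), put $P=A'\cap B$. Call a vertex $v$ *good* if $P1_v$ is of type II$_1$ with centre $A1_v$.

Suppose that $e$ is wide, and let $p_0\in A$ be the projection onto a sheet of $\rho_e$ or $\rho_{\bar e}$. The algebra $Q_0=p_0B_ep_0$ is the tensor product of $Z_e$ with a II$_1$ factor. It has centre $Ap_0$ and lies in $Pp_0$. By (F4), the centre of $Pp_0$ is contained in $Q_0'\cap Q_0=Ap_0$. Also $Pp_0$ is of type II$_1$, since it is finite and contains $Q_0$. So both ends of $e$ are good.

Suppose that $e$ is balanced. By (E2), a partial isometry in $B_e$ conjugates $A1_{s(e)}$ onto $A1_{r(e)}$. So one end of $e$ is good if and only if the other is.

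Starting at $d$ and moving along the spanning tree, we see that every vertex is good. Thus $A\subseteq B$ is factorial.

Finally, every branch is implemented by an element of the form $1\otimes x$. This follows from (E3) for $e\ne d$, and from the factoriality of $N_0$ for $e=d$. The branches generate $\mathcal R$, so Lemma 2.3(1) completes the proof. ∎

### 4.2. Absorption of bimodules

The next result is where the type III hypothesis enters.

**Proposition 4.5.** *Let $A\subseteq B$ be factorial, and let $\mathcal R$ be a type III relation such that every element of $[[\mathcal R]]$ is implemented in $B$. Let $q\in A'\cap B$ be a projection for which $\{E_A(q)>0\}$ is a complete section. Then, as $B$-bimodules,*
$$L^2(B)q\otimes_AqL^2(B)\cong L^2(B)\otimes_AL^2(\mathcal R)^{\oplus\infty}\otimes_AL^2(B).$$

*Proof.* Put $P=A'\cap B$, so that $E_A|_P$ is the centre-valued trace of $P$.

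*Step 1: bimodules indexed by functions.* Given a measurable $F\colon X\to[0,\infty]$, choose projections $q_i\in P$ with $\sum_iE_A(q_i)=F$. Define the $B$–$A$-bimodule
$$\mathcal L(F)=\bigoplus_iL^2(B)q_i.$$
The function $F$ determines $\bigoplus_iq_i$ up to equivalence in $P\bar\otimes\mathcal B(\ell^2)$. So $\mathcal L(F)$ is well defined up to isomorphism, and it is countably additive in $F$.

Put $\mathcal K(F,F')=\mathcal L(F)\otimes_A\overline{\mathcal L(F')}$ and $\mathcal K(F)=\mathcal K(F,1)$. We have $\mathcal K(F,1_SF')\cong\mathcal K(1_SF,F')$ for every measurable set $S$. Additivity in each variable gives
$$\mathcal K(F,2^{-k})\cong\mathcal K(2^{-k}F,2^{-k})^{\oplus2^k}\cong\mathcal K(2^{-k}F,1).$$
Every $F'$ is a countable sum of functions $2^{-k}1_S$. Hence
$$\mathcal K(F,F')\cong\mathcal K(FF').\tag{4.2}$$

*Step 2: transport.* Let $\theta\colon U\to V$ lie in $[[\mathcal R]]$, and let $F$ vanish off $V$. We claim that
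$$\mathcal L(F)\otimes_AL^2(\theta)\cong\mathcal L((F\circ\theta)\,\omega_\theta),\tag{4.3}$$
where functions on $U$ are extended by zero.

By additivity we may assume that $F=E_A(p)$ for a projection $p\in P1_V$. The left side is then $L^2(B)p$, with $a\in A$ acting on the right as $\theta_*(a)$. Write $p=\sum_iu_iu_i^*$ as in Lemma 2.3(2). The map $\xi\mapsto(\xi u_i)_i$ is a bimodule isomorphism onto $\bigoplus_iL^2(B)u_i^*u_i$. For positive $a\in A$,
$$\sum_i\tau(u_i^*u_ia)=\tau(\theta_*(a)p)=\int_Ua\,(F\circ\theta)\,\omega_\theta\,d\mu.$$
This proves (4.3).

Now insert $L^2(\theta)\otimes_A\overline{L^2(\theta)}\cong L^2(A1_V)$ in the middle of $\mathcal K(F,1_V)$. Applying (4.3) on both sides, and then (4.2), we obtain
$$\mathcal K(F)\cong\mathcal K((F\circ\theta)\,\omega_\theta^2).\tag{4.4}$$

By (4.3), $L^2(B)\otimes_AL^2(\theta)\otimes_AL^2(B)\cong\mathcal K(\omega_\theta1_U)$. The right side of the proposition is therefore $\mathcal K(\infty)$, where $\infty$ denotes the constant function. By (4.2), the left side is $\mathcal K(F_0)$ with $F_0=E_A(q)^2$.

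*Step 3: $\mathcal K(F_0)$ has infinite multiplicity.* Let $\mathcal N$ be the von Neumann algebra of $B$-bimodule endomorphisms of $\mathcal K(\infty)$. Every $\mathcal K(F)$ embeds in $\mathcal K(\infty)$, and so defines an equivalence class $[F]$ of projections in $\mathcal N$.

Suppose that $[F_0]$ is not properly infinite. Then some central summand of it is nonzero and finite. So $\mathcal N$ has a normal tracial weight with $0<\operatorname{Tr}[F_0]<\infty$.

The map $F\mapsto\operatorname{Tr}[F]$ is countably additive and vanishes on null functions. Hence $\operatorname{Tr}[F]=\int Fh\,d\mu$ for some $h\colon X\to[0,\infty]$. The set $Y=\{0<h<\infty\}$ is non-null, since $0<\int F_0h\,d\mu<\infty$. Applying (4.4) to $F=1_{\theta(S)}$ gives
$$\int_S(h\circ\theta)\,\omega_\theta\,d\mu=\int_Sh\,\omega_\theta^2\,d\mu\qquad(S\subseteq U).$$
Thus $h\circ\theta=\omega_\theta h$ for all $\theta\in[[\mathcal R]]$. It follows that $Y$ is invariant, and that $h^{-1}\mu|_Y$ is a nonzero $\sigma$-finite invariant measure. This contradicts the type III hypothesis.

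So $[F_0]$ is properly infinite. With $S=\{F_0>0\}$ we obtain
$$\mathcal K(F_0)\cong\mathcal K(F_0)^{\oplus\infty}\cong\mathcal K(\infty\cdot1_S).$$

*Step 4: spreading over $X$.* As $S$ is a complete section, there are maps $\theta_i\colon U_i\to V_i\subseteq S$ in $[[\mathcal R]]$ whose domains partition $X$. By (4.4),
$$\mathcal K(\infty\cdot1_S)\cong\mathcal K(\infty\cdot1_S)\oplus\bigoplus_i\mathcal K(\infty\cdot1_{V_i})\cong\mathcal K(\infty\cdot1_S)\oplus\bigoplus_i\mathcal K(\infty\cdot1_{U_i})\cong\mathcal K(\infty).$$
This completes the proof. ∎

### 4.3. The isomorphism

**Proposition 4.6.** *If $\mathcal G$ is prepared and $\mathcal R=\mathcal R_{\mathcal G}$ is of type III, then $M\cong_A\Phi(\mathcal R)$.*

*Proof.* Take $B$ and $q$ from Lemma 4.4, and put $\mathcal K=L^2(B)q\otimes_AqL^2(B)$. By Proposition 4.5 we have $\mathcal K\cong\mathcal K\oplus\mathcal K$. The same proposition and Proposition 2.5(2) give $\Phi(B,\mathcal K)\cong_BB*_A\Phi(\mathcal R)$. Therefore, over $B$,
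$$M\cong\Phi(B,\mathcal K\oplus\mathcal K)\cong M*_B\Phi(B,\mathcal K)\cong M*_B(B*_A\Phi(\mathcal R))\cong M*_A\Phi(\mathcal R).$$
Now apply Lemma 4.3. ∎

*Proof of Theorem 4.1.* By Lemma 4.2 and Propositions 3.2 and 3.5, we may replace $\mathcal G$ by a prepared graph of groups whose relation is of type III. The projection $1_v$ has central support $1$ in $M$. So Propositions 4.6 and 3.5 give
$$L(\pi_1(\mathcal G))=1_vM1_v\cong\Phi(\mathcal R_{\mathcal G}).\qquad∎$$

**Corollary 4.7.** *Let $\mathcal G$ be admissible. Then $L(\pi_1(\mathcal G))$ is a factor if and only if $\mathcal R_{\mathcal G}$ is ergodic. In that case its Murray–von Neumann fundamental group is $\mathbb R_{>0}$.*

*Proof.* Combine Theorem 4.1 with Lemma 3.4 and Proposition 3.5. ∎

## 5. Classification

We now show that the model loses no information. For Baumslag–Solitar groups the invariance of the relation is the theorem of [MV14], and we follow its plan.

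**Theorem 5.1.** *Let $\mathcal G_1$ and $\mathcal G_2$ be admissible, with ergodic relations. The following are equivalent:*

1. *$L(\pi_1(\mathcal G_1))$ and $L(\pi_1(\mathcal G_2))$ are isomorphic;*
2. *they are stably isomorphic;*
3. *$\mathcal R_{\mathcal G_1}$ and $\mathcal R_{\mathcal G_2}$ are isomorphic as nonsingular equivalence relations.*

We use a theorem of Ozawa [BO08, Definition 15.1.2 and Theorem 15.1.5]. A countable group $K$ is *bi-exact relative to* a subgroup $K_0$ if it is exact and there is a map $m\colon K\to\operatorname{Prob}(K)$ such that, for all $g,h\in K$,
$$\|m(gxh)-g\,m(x)\|_1\to0$$
as $x$ leaves every finite union of sets $g'K_0h'$. The theorem states that if $Q\subseteq L(K)$ has non-amenable relative commutant, then $Q$ embeds in $L(K_0)$ inside $L(K)$ in the sense of Popa. That is, $\ell^2(K)$ has a nonzero $Q$–$L(K_0)$-subbimodule that is finitely generated as a right module.

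**Lemma 5.2.** *The group $K=\pi_1(\mathcal G)$ is bi-exact relative to any vertex group $G_v$.*

*Proof.* The group $K$ is exact [Gue02]. It acts on the locally finite universal covering tree, and $G_v$ is the stabiliser of a vertex $o$. Each set $\{x\mid d(o,xo)\le r\}$ is a finite union of cosets of $G_v$. So it suffices to take limits as $d(o,xo)\to\infty$.

Choose representatives $y_i$ of the vertex orbits, and write each vertex as $y=k_yy_{i(y)}$. Then $c(g,y)=k_{gy}^{-1}gk_y$ lies in the abelian stabiliser of $y_{i(y)}$. Enumerate $K=\{g_1,g_2,\dots\}$. Choose a probability measure $\beta_{i,l}$ on the stabiliser of $y_i$ that is $1/l$-invariant under the finitely many elements $c(g_j,y)$ with $j\le l$, $d(o,y)\le l$ and $i(y)=i$. Put
$$\nu_y=\frac1n\sum_{l=n+1}^{2n}k_y\beta_{i(y),l},\qquad n=\max\{1,d(o,y)\}.$$
Since $|d(o,gy)-d(o,y)|\le d(o,go)$, we have $\|\nu_{gy}-g\nu_y\|_1\to0$ as $y\to\infty$, for each $g$.

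Let $m(x)$ be the average of $\nu_y$ over the vertices of the geodesic $[o,xo]$. The geodesics $[o,gxho]$ and $g[o,xo]$ differ in a number of vertices bounded in terms of $g$ and $h$. So $m$ has the required property. ∎

*Proof of Theorem 5.1.* Corollary 4.7 gives (1)$\Leftrightarrow$(2). Theorem 4.1 and Proposition 3.5 give (3)$\Rightarrow$(1).

Assume (1). By Lemma 4.2 we may take both graphs of groups to be prepared. Put $K_i=\pi_1(\mathcal G_i)$, and identify $L(K_1)$ and $L(K_2)$ with a single factor $N$. Choose a vertex in each graph. Let $A_i=L^\infty(X_i,\mu_i)\subseteq N$ be the algebra of the vertex group, and let $\mathcal R_i$ be the restriction of $\mathcal R_{\mathcal G_i}$ to $X_i$.

By Proposition 4.6 and Lemma 3.4, the algebra $P_i=A_i'\cap N$ is non-amenable and has centre $A_i$. Moreover, the partial isomorphisms of $X_i$ implemented in $N$ are exactly those in $[[\mathcal R_i]]$.

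By Lemma 5.2 and Ozawa's theorem, $L^2(N)$ has a nonzero $A_1$–$A_2$-subbimodule that is finitely generated on the right. Let $\mathcal H$ be the closed span of all such subbimodules. The vertex groups are commensurated, so each of their double cosets is a finite union of left cosets. Consequently $\mathcal H$ is invariant under left multiplication by $K_1$ and right multiplication by $K_2$. As $N$ is a factor, $\mathcal H=L^2(N)$.

Let $\nu$ be a scalar spectral measure on $X_1\times X_2$ for the commuting left action of $A_1$ and right action of $A_2$. A subbimodule that is finitely generated on the right is a direct integral over $X_2$ of finite-dimensional spaces. Its spectral measure is therefore carried by finitely many graphs of maps from subsets of $X_2$ to $X_1$. So $\nu$ is carried by countably many such graphs. By symmetry, it is also carried by countably many graphs of maps from subsets of $X_1$ to $X_2$.

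Intersecting one graph of each kind, we find a Borel bijection $\psi\colon U_2\to U_1$ whose graph is not $\nu$-null. The marginals of $\nu$ are absolutely continuous with respect to the $\mu_i$. After shrinking $U_1$ and $U_2$ to the sets where the marginals on this graph have positive density, $\psi$ is nonsingular.

Take the polar part of a nonzero vector supported on the graph of $\psi$. This gives a nonzero partial isometry $u\in1_{U_1}N1_{U_2}$ with
$$ua=\psi_*(a)u\qquad(a\in A_2).$$
Then $q_1=uu^*\in P_1$ and $q_2=u^*u\in P_2$. Shrinking once more, we may assume that $q_i$ has central support $1_{U_i}$ in $P_i$.

Let $\theta\in[[\mathcal R_2|_{U_2}]]$, and let $S$ be a non-null subset of its domain. The space $N_\theta1_S$ is a nonzero $P_2$-bimodule supported under $1_{U_2}$. Hence $q_2N_\theta1_Sq_2\ne0$, and so $uN_\theta1_Su^*\ne0$. Thus $\psi\theta\psi^{-1}$ is implemented in $N$ relative to $A_1$, and lies in $[[\mathcal R_1]]$.

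The same argument applies to $\psi^{-1}$. So $\psi$ is an isomorphism from $\mathcal R_2|_{U_2}$ to $\mathcal R_1|_{U_1}$. Since the relations are ergodic and of type III, (3) follows. ∎

## 6. Generalised Baumslag–Solitar graphs of groups

A graph of groups is *generalised Baumslag–Solitar* (GBS) if all its vertex and edge groups are $\mathbb Z$. Each $\alpha_e$ is then multiplication by a nonzero integer $m_e$, and $n_e=|m_e|$.

We use two classical theorems. An orbit relation of a countable amenable group is hyperfinite, as are its subrelations and restrictions [CFW81]. For each $0<\lambda\le1$, there is exactly one ergodic hyperfinite relation of type III$_\lambda$ up to isomorphism [Kri76].

**Proposition 6.1.** *Let $\mathcal G$ be a non-unimodular GBS graph of groups. Then $\mathcal R_{\mathcal G}$ is ergodic and hyperfinite. It is of type III$_\lambda$ if $\Lambda(\mathcal G)=\lambda^{\mathbb Z}$ with $0<\lambda<1$, and of type III$_1$ if $\Lambda(\mathcal G)$ is not cyclic.*

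*Proof.* Each $X_v$ is $\mathbb R/\mathbb Z$, and $\rho_e(x)=m_ex$. By Proposition 3.2 it suffices to study the restriction of $\mathcal R_{\mathcal G}$ to a single $X_v$.

Identify $X_v$ with $[0,1)$. Related points then lie in the same orbit of the solvable group $\mathbb Q\rtimes\mathbb Q^\times$ acting affinely on $\mathbb R$. So the relation is hyperfinite.

Let $\Theta_v\supseteq\mathbb Z$ be the group of those $t\in\mathbb R$ for which $x$ is related to $x+t$ for every $x\in X_v$. For each real $x$, the class of $x$ in $X_{r(e)}$ is related to the class of $(m_e/m_{\bar e})x$ in $X_{s(e)}$. It follows that
$$\Theta_{s(e)}=(m_e/m_{\bar e})\,\Theta_{r(e)}.$$
Hence $\Theta_v$ is invariant under multiplication by $\Lambda(\mathcal G)$, and is dense in $\mathbb R$. The translations by $\Theta_v$ form an ergodic measure-preserving subrelation on $X_v$.

Any two related points of $X_v$ are joined by a chain of branches along a closed path. So the Radon–Nikodym cocycle takes its values in $\Lambda(\mathcal G)$. Composing branches along a given closed path shows that each value is attained on a non-null set. After composing on both sides with translations from $\Theta_v$, each value is attained inside any prescribed non-null set.

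The positive part of the ratio set is therefore the closure of $\Lambda(\mathcal G)$ in $\mathbb R_{>0}$. Finally, a non-cyclic subgroup of $\mathbb R_{>0}$ is dense. ∎

**Theorem 6.2.** *Let $\mathcal G_1$ and $\mathcal G_2$ be non-unimodular GBS graphs of groups with non-amenable fundamental groups. Then each $L(\pi_1(\mathcal G_i))$ is a II$_1$ factor with fundamental group $\mathbb R_{>0}$. The two factors are isomorphic if and only if either $\Lambda(\mathcal G_1)=\Lambda(\mathcal G_2)$ or neither modular group is cyclic.*

*Proof.* After contracting edges, both graphs of groups are admissible. Apply Proposition 6.1, Krieger's theorem, Corollary 4.7 and Theorem 5.1. ∎

The group $BS(m,n)$ is the fundamental group of a single loop with modular group $|m/n|^{\mathbb Z}$. It is non-amenable when $|m|,|n|\ge2$. This gives the result announced in the introduction.

**Corollary 6.3.** *Let $2\le|m|<|n|$ and $2\le|m'|<|n'|$. Then $L(BS(m,n))\cong L(BS(m',n'))$ if and only if $|m/n|=|m'/n'|$. Every amplification of $L(BS(m,n))$ is isomorphic to $L(BS(m,n))$.*

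**Example 6.4.** The groups $BS(2,3)$, $BS(2,-3)$ and $BS(4,6)$ have different abelianisations and the same factor. Every group in Theorem 6.2 with cyclic modular group has the factor of a Baumslag–Solitar group. All the others have the factor of
$$\langle a,s,t\mid sas^{-1}=a^2,\ tat^{-1}=a^3\rangle.$$

The factor and the boundary $C^*$-algebra $C^*(\mathcal G)$ retain different information. For $m,n\ge2$, Mundey and Rennie [MR20, Section 6.3] found that both $K$-groups of $C^*(\mathcal G)$ are $\mathbb Z^2\oplus\mathbb Z/\gcd(m-1,n-1)$. So $BS(3,5)$ and $BS(6,10)$ have non-isomorphic boundary algebras but isomorphic factors. On the other hand, $BS(2,3)$ and $BS(2,5)$ give the same $K$-groups but non-isomorphic factors.

**Example 6.5.** Theorem 5.1 also compares graphs with different vertex groups. Let $\sigma$ be the injective shift on $\bigoplus_{\mathbb N}\mathbb Z/2$. Consider the loop with this vertex and edge group, with $\alpha_e=\sigma^2$ and $\alpha_{\bar e}=\sigma$. It is admissible, with indices $4$ and $2$.

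Its relation is generated by the one-sided shift on $\{0,1\}^{\mathbb N}$ with the uniform product measure. This relation is ergodic and hyperfinite of type III$_{1/2}$. The fundamental group of the loop therefore has the same factor as $BS(2,4)$.

**Remark 6.6.** The remaining Baumslag–Solitar groups behave differently. For $|n|\ge2$, the amenable group $BS(1,n)$ has factor $R$. For $n\ge2$, the element $a^n$ is central in $BS(n,n)$. The argument for (4.1), together with [Dyk93], gives
$$L(BS(n,n))\cong L^\infty(\mathbb T)\bar\otimes(\mathbb C^n*L(\mathbb Z))\cong L^\infty(\mathbb T)\bar\otimes L(\mathbb F_{2-1/n}).$$
Comparing these algebras amounts to comparing interpolated free group factors. Their relations have finite classes, so Proposition 4.5 does not apply to them.
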